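\documentclass[10pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\ep}{\varepsilon}
\newcommand{\id}{{\rm id}}

\begin{document}

\begin{center}
{\LARGE\bf On irrational mode locking for $C^r$-diffeomorphisms of ${\rm T^2}$}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We study vertical rotation intervals of torus diffeomorphisms, with no twist condition. We show that there is a quadratic irrational $\omega$ such that, for all large $r$, including $r=\infty$, every Dehn twist class contains a non-empty $C^r$-open set of diffeomorphisms whose vertical rotation interval is exactly $[-\omega,\omega]$. So the generic rationality of the endpoints, known for twist maps, is false in general.

The same construction works in the identity class. There it gives a $C^r$-open set of diffeomorphisms whose rotation sets have interior and are not rational polygons, in contrast with Passeggi's theorem for generic homeomorphisms. The examples are the perturbations of a diffeomorphism which reproduces itself under renormalization and, in doing so, corrects its own errors.
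\end{abstract}

\section{Introduction and main results}

The rotation number of a circle diffeomorphism can be locally constant only if it is rational. Since the introduction of rotation sets in \cite{mz1}, much work has gone into deciding whether the torus behaves in the same way.

In the $C^0$ topology it does. Addas-Zanata \cite{az04} proved that an irrational extreme point makes the rotation set unstable, and Passeggi \cite{pas} proved that the rotation set of a generic homeomorphism is a locally constant rational polygon. Area-preserving versions are in \cite{gk} and, for the instability in class $C^1$, in \cite{gui}. Locking at rational points is studied in \cite{al}. Boyland, de Carvalho and Hall \cite[Section 8]{bch} asked what generic rotation sets look like in the $C^r$ category. Recently, Addas-Zanata \cite{az25} gave an answer for twist maps: for every $r\geq1$, the endpoints of the vertical rotation interval are $C^r$-generically rational and locally constant. The rationality comes from a monotonicity property of twist maps.

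We consider the two problems that this leaves:

\begin{itemize}
\item are the endpoints $C^r$-generically rational when the twist condition is dropped?
\item in the identity class, is a $C^r$-generic rotation set with interior a rational polygon?
\end{itemize}

For large $r$, both answers are negative.

\begin{description}
\item[Notations and definitions:]\

1) For $k\in\mathbb Z$, ${\rm Diff}_k^r({\rm T^2})$ is the space of $C^r$-diffeomorphisms of ${\rm T^2}=\mathbb R^2/\mathbb Z^2$ homotopic to $(x,y)\mapsto(x+ky,y)$. For $k\neq0$ this is a Dehn twist class.

2) Let $\widehat f$ be a lift of $f$ to ${\rm T^1}\times\mathbb R$ and let $p_2$ be the vertical coordinate. The vertical rotation interval $\rho_V(\widehat f)$ is the set of limits of sequences $(p_2\widehat f^{n_i}(z_i)-p_2(z_i))/n_i$ with $n_i\to\infty$.

3) For $k=0$, the rotation set $\rho(\widetilde f)$ of a lift to $\mathbb R^2$ is defined in the same way, using both coordinates. It is compact and convex \cite{mz1}.
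\end{description}

\begin{theorem}\label{t1}
There are an integer $r_0$ and a quadratic irrational $\omega>0$ with the following property. For every $k\neq0$ and $r_0\leq r\leq\infty$, there is a non-empty open subset of ${\rm Diff}_k^r({\rm T^2})$ in which every map has a lift with $\rho_V(\widehat f)=[-\omega,\omega]$.
\end{theorem}

\begin{theorem}\label{t2}
For $r_0\leq r\leq\infty$, there is a non-empty open subset of ${\rm Diff}_0^r({\rm T^2})$ in which every map has a lift whose rotation set has interior and has vertical projection $[-\omega,\omega]$.
\end{theorem}

In Theorem \ref{t2}, the supporting line at height $\omega$ contains an extreme point, and this point is irrational. So we have the following.

\begin{corollary}
Let $r\geq r_0$. In every Dehn twist class, the diffeomorphisms whose vertical rotation interval has a rational endpoint are not $C^r$-dense. Among diffeomorphisms whose rotation set has interior, those for which it is a rational polygon are not $C^r$-dense.
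\end{corollary}

In particular, the twist condition cannot be removed from Theorems 1 and 2 of \cite{az25}. Being open, our sets contain real analytic maps. We do not compute $r_0$. We also make no claim in the area-preserving case, as Lemma \ref{tune} uses a map with non-constant Jacobian.

Several ideas in the proof come from elsewhere. The realization of prescribed dynamics as a renormalization follows the spirit of Turaev \cite{tu} and of Berger, Gourmelon and Helfter \cite{bgh}. Self-reproduction from a description which is both executed and copied is von Neumann's idea \cite{vn}. Its combination with error correction was developed for automata and tilings in \cite{gacs} and \cite{drs}. Cancelling a systematic error by repeating it in several frames is the principle of the dynamically corrected gates of \cite{kv}. No theorem of these works is used.

\section{Basic tools}

\subsection{Parameters, words and errors}

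We choose, in this order, a large integer $r$, a much larger integer $A$, and a small $\ep>0$ such that
$$\delta:=\ep^{1/(10r)}$$
is a power of $1/2$. The letter $C$ denotes exponents that depend on none of these choices, and $C_r$ exponents that depend only on $r$. Constants in $O(\cdot)$ may depend on $r$ and $A$, but not on $\ep$. Conclusions about approximations and errors concern derivatives up to a fixed order depending on $r$.

\begin{itemize}
\item An object is {\it smooth at scale $a$, of size $b$}, if its $j$-th derivatives are $O(ba^{-j})$.
\item A family of maps or isotopies is {\it bounded} if it has a common compact support and, together with its inverses, has derivatives $O(1)$. It is {\it moderate} if these derivatives are $O(\ep^{-C_r})$.
\item We write $f\approx g$ if $f-g$ and its derivatives are $O(\ep^{A-C_r})$.
\item A quantity depending linearly on $e$ is {\it negligible} if it is $O(\ep^{r-C}\|e\|)$.
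\end{itemize}

A word $g_1\cdots g_n$ in diffeomorphisms is performed from left to right. Its {\it frames} are the maps $\psi_i=g_{i-1}\circ\cdots\circ g_1$, and its {\it value} is $\psi_{n+1}$. If each $g_i$ is replaced by $g_i\circ(\id+e_i)$, then to first order the value becomes $\psi_{n+1}\circ(\id+E)$, where
$$E=\sum_i\psi_i^*e_i$$
is the {\it error} of the word. If $e_i=g_i^*h_{i+1}-h_i$ is a {\it coboundary}, the sum telescopes to $\psi_{n+1}^*h_{n+1}-h_1$. Coboundaries are infinitesimal changes of coordinates.

We use two known results.

\medskip\noindent{\bf Splitting} (\cite{hlw}, Sections II.4 and II.5). Let $\Phi^i_\eta$, $1\leq i\leq n$, be smooth families of diffeomorphisms with $\Phi^i_0=\id$ and velocities $X_i$ at $\eta=0$. For every $p$, the flow of $\sum a_i(t)X_i$ during a time $\eta$ agrees, to order $p$ in $\eta$, with a product of at most $c(p)n$ maps $(\Phi^i_{\eta'})^{\pm1}$, where $\eta'=O(\eta\sup|a_i|)$.

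\medskip
So if the data are smooth at scale $\ep^C$ and their size and number are at most $\ep^{-C}$, a step $\eta=\ep^{C'}$ gives accuracy $\ep^A$. Only the order $p$ depends on $A$.

\medskip\noindent{\bf Smooth perfectness} (\cite{hrt}, Theorem 1). On a surface, every compactly supported $C^\infty$-diffeomorphism close to the identity is a product of four commutators whose factors depend smoothly on it.

\medskip
The factors can be taken with support in any prescribed neighborhood of a fixed compact support (\cite{hrt}, proof of Theorem 2). By subdivision, the end of a bounded isotopy of a rectangle is a product of $O(1)$ commutators of ends of bounded isotopies of a slightly larger rectangle.

\subsection{Sums of pull-backs}

Let $\mu(x,y)=(x/(1+x),y)$, and let $j^r$ denote the $r$-jet at the origin.

\begin{lemma}\label{tune}
Let $V$ be a finite-dimensional space of smooth vector fields on the disc of radius $1/2$, and let $\mathcal P$ be the space of $V$-valued polynomials in $t$ of degree at most $d$. There is an integer $n$ such that, for all distinct $t_1,\dots,t_n$ and every linear map $\Lambda$ from $\mathcal P$ to $r$-jets of vector fields,
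$$\sum_{j=1}^n j^r\big(\varphi_j^*P(t_j)\big)=\Lambda(P)\quad\text{for all }P\in\mathcal P,$$
for some maps $\varphi_j=\alpha_j\circ\sigma_j\circ L_j\circ\mu_j$. Here $\alpha_j$ is a rigid motion, $L_j\in{\rm SL}_2(\mathbb R)$, $\mu_j\in\{\id,\mu\}$, and $\sigma_j(x,y)=(x,y+b_jx^{m_j+1})$ with $0\leq m_j\leq r$. Only the numbers $b_j$ depend on $\Lambda$, and they do so continuously.
\end{lemma}

{\it Proof.} Choose finitely many rigid motions $\alpha$ such that the functionals $Z\mapsto dx(\alpha^*Z)(0)$ span $V^*$. Choose finitely many $L$ such that, for each $m\leq r$, the fields $L^*(x^m\partial_y)$ span the divergence-free homogeneous fields of degree $m$. This is possible because powers of linear forms span the homogeneous Hamiltonians. Take $d+1$ indices $j$ for each choice of $(\alpha,m,L,\mu_j)$.

For $\sigma=(x,y+bx^{m+1})$ we have
$$\sigma^*Z-Z=-b(m+1)\,dx(Z)(0)\,x^m\partial_y+O(|z|^{m+1}),\qquad {\rm div}(\sigma^*Z-Z)=O(|z|^{m+1}).$$
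So the $b_j$ with $m_j=m$ and $\mu_j=\id$ add to the sum a term whose leading part is an arbitrary divergence-free homogeneous field $Y(P)$ of degree $m$, linear in $P$. They do not change the divergence up to degree $m$. Those with $\mu_j=\mu$ also add such a term. Since $\log\det D\mu=-2\log(1+x)$, they change the divergence by $2\,dx(Y(P))+O(|z|^{m+1})$, and $dx(Y)$ is an arbitrary homogeneous polynomial of degree $m$.

Start with all $b_j=0$, and let $R$ be the difference between the two sides of the equation. Suppose that $R$ and ${\rm div}R$ are $O(|z|^m)$, which is no condition if $m=0$. Use the indices with $m_j=m$, $\mu_j=\mu$ to cancel the degree $m$ part of ${\rm div}R$. The degree $m$ part of $R$ is still divergence-free, and the indices with $m_j=m$, $\mu_j=\id$ cancel it. Now $R$ and ${\rm div}R$ are $O(|z|^{m+1})$, and we continue. $\Box$

\subsection{Words that correct their own errors}\label{correct}

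Consider a set of points, called {\it centers}, of $O(1)$ different kinds. Each center $c$ has a scale $\varrho_c\in[\ep^C,1]$, and the discs of radius $\varrho_c/4$ about the centers are disjoint. Near $c$ we use the coordinate $z=(\cdot-c)/\varrho_c$ and the magnified coordinate $u=z/\delta$.

Words are made of $O(1)$ diffeomorphisms, called {\it operations}. They include the idle operation $1$ and are closed under inversion. We are free to add {\it local} operations. These are supported in the above discs and, in the coordinate $z$ or $z/\delta^{1/3}$, are ends of bounded isotopies. We usually specify only their germs.

Put $\ell=\delta^{-r}$. All words in this subsection have length $O(\ell)$. An operation $o$ performed at time $t$ has an unknown error $e_o(t)$, and no relation between $e_o$ and $e_{o^{-1}}$ is assumed. The words must not depend on the errors, about which we assume:

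\medskip\noindent{\bf (H)} {\it Near the points visited from $c$, the field $e_o(t)$ has size $\|e\|$ and is smooth at scale $\delta^{1/2}\varrho_c$ in space and at scale $\ell/\ep$ in $t$.}

\medskip
By Taylor's formula, for bounded $u$ and $t=O(\ell)$, each $e_o$ is a polynomial of degree $O(1)$ in $(u,t/\ell)$, up to a negligible term. We then simply say that it is {\it polynomial}, and we take norms in these variables. We omit negligible terms in this subsection.

For a word $s$ started at time $t$, let $E_s(t)$ be its error. Its {\it relative error} is $E_s$ minus the error of the idle word of the same length. Let $P_s$ be the relative error multiplied by $\ell/|s|$.

\begin{lemma}\label{feed}
For each center $c$, let $s_{c,1},\dots,s_{c,n}$ be words with moderate frames whose values are $\approx\id$ on the disc of radius $\delta^{1/3}\varrho_c$ about $c$. Assume that, near every center, the values and errors of these words and of their inverses are polynomial. Then there is $T_0=O(\ell)$ with the following property. Given $T_0\leq T=O(\ell)$ and linear maps $\Lambda_c$ of norm $O(1)$, there is a word of length $T$ with moderate frames, whose value is $\approx\id$ everywhere, and whose relative error at time $0$ has $r$-jet $\Lambda_c(P_{s_{c,1}},\dots,P_{s_{c,n}})$ at each $c$.
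\end{lemma}

{\it Proof.} First we replace the given words by words whose value is $\approx\id$ everywhere. Let $s=s_{c,i}$, and let $I$ be the idle word of the same length. Let $a$ be a local operation supported in the disc where $s\approx\id$, whose germ in $u$ is a unit translation along an axis or the dilation by $2$. The three words
$$a\,s\,a^{-1}s^{-1},\qquad 1\,s\,1\,s^{-1},\qquad a\,I\,a^{-1}I$$
have value $\approx\id$ everywhere. Near $c$, the relative error of the first, minus those of the other two, is $(a^*-1)(E_s-E_I)(t+1)$. No non-zero polynomial field is invariant under all three choices of $a$. So these errors determine $E_s-E_I$ by a bounded linear map.

Repeat each of these words to fill a {\it slot} of length $\ell_*=O(\ell)$, completing with idle operations. This sums the relative error over an arithmetic progression of times, and averaging polynomials over a bounded interval has a bounded inverse. So the $P_s$ are bounded linear functions of the relative errors of the slot words.

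Each map $\varphi_j$ of Lemma \ref{tune}, read in $u$, is the value of a word of length $2\ell$ in local operations. Indeed, $\mu$ is the $\delta^{-1}$-th iterate of the same map in $z$, and $\sigma_j$ is the $\delta^{-m_j}$-th iterate of the same map in $z$. We extend these two germs as time-one maps of a horizontal and a vertical field, with product cutoffs of type $e^{-1/x}$. Then the derivatives of their iterates grow polynomially, so the frames are moderate. The numbers $b_j$ may differ from center to center. We look for a word
\begin{equation}\label{slots}
(\varphi_1\,[\text{slot}]\,\varphi_1^{-1})(\varphi_2\,[\text{slot}]\,\varphi_2^{-1})\cdots(\varphi_{n'}\,[\text{slot}]\,\varphi_{n'}^{-1}).
\end{equation}

The $\varphi_j$ have errors too. To measure them, let $\Sigma(l)$ be the word (\ref{slots}) with every slot replaced by an idle word of length $l$, and let $R(t,l)$ be its relative error. On $|u|<1/2$ this is a polynomial in $(t/\ell,l/\ell)$ of some degree $d$, with values in a finite-dimensional space $V$. The sums over the iterates of $\mu$ are put in this form by the Euler--Maclaurin formula, and all other terms are polynomials or their pull-backs by $\mu$. Neither $d$ nor $V$ depends on $\ep$, on $n'$ or on the $b_j$. By interpolation,
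$$R(0,\ell_*)=\sum_{i=0}^d\lambda_iR(0,i\ell),\qquad\lambda_i=O(1).$$

Add $\Sigma(0),\Sigma(\ell),\dots,\Sigma(d\ell)$, completed with idle operations, to the list of slot words, and enlarge $\mathcal P$ to contain all their errors. Give each slot word the number of slots required by Lemma \ref{tune}. This fixes $n'$. Then take $\ell_*$ to be a multiple of $\ell$ so large that all slot words fit.

The relative error of (\ref{slots}) is $R(0,\ell_*)+\sum_j\varphi_j^*P_j(t_j)$, where $P_j$ is the relative error of the $j$-th slot word and $t_j$ is its starting time. By Lemma \ref{tune}, the $r$-jet of the last sum can be any linear function of the relative errors of the slot words. We choose the function $\Lambda_c-j^r\sum\lambda_iR(0,i\ell)$. Finally, add idle operations to reach length $T$. $\Box$

\begin{proposition}\label{rigid}
Suppose that all centers have the same scale $\varrho$. Let $g$ be a moderate operation of one of the following kinds.
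\begin{enumerate}
\item Near each center, $g$ has bounded derivatives in $z$. It is either a translation by at most $\delta$, or it fixes the center with derivative $\id$.
\item It translates the disc about each center onto the disc about a center.
\end{enumerate}
Then there is a word of length $T=O(\ell)$, with moderate frames and value $\approx g$ everywhere, whose error at time $t$ is
\begin{equation}\label{cob}
g^*h(t+T)-h(t)
\end{equation}
on the discs of radius $O(\ep^2\varrho)$ about the centers. The field $h(t)$ is polynomial near each center. It is a fixed linear function of the errors at time $t-1$, and does not depend on $g$.
\end{proposition}

{\it Proof.} We use local operations with the following germs in $z$.
\begin{itemize}
\item The {\it affine} operations: the translations $\tau_1,\tau_2$ by $\delta$ along the axes, the maps $D_1={\rm diag}(2,1)$, $D_2={\rm diag}(1,2)$ and $D=2\,\id$, and generators of ${\rm SL}_2(\mathbb Z)$.
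\item Three {\it chains} $c_j=\exp(\delta^jX)$, $0\leq j\leq20rA$, where $X$ is a cutoff of $\delta\partial_y$, of $(\log2)y\partial_y$, or of $(\log2)xy\partial_y$. They begin with $\tau_2$, with $D_2$, and with $q(x,y)=(x,2^xy)$. Let $D'$ be the member $c_1$ of the second chain.
\end{itemize}

In the first case, near each center, $g$ is $\approx$ the value of a {\it reference word} of length $O(1/\delta)$ in these operations, on $|z|\leq\delta^{1/3}$. Indeed, the flow of a chain at any bounded time is obtained by expanding the time in base $1/\delta$. This gives the translations. The ${\rm SL}_2(\mathbb Z)$-conjugates of $xy\partial_y$ span all quadratic fields, and these generate all fields of higher degree. So a product of $O(1)$ of their flows realizes any bounded jet tangent to the identity, of any fixed order.

We apply Lemma \ref{feed} to the words that express the following relations.
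\begin{enumerate}
\item[(R1)] $o\,o^{-1}$ and $o\,1\,o^{-1}$, for all these operations and for $g$.
\item[(R2)] The two translations commute, $D$ commutes with the linear operations, and each linear operation conjugates $\tau_i$ to the appropriate product of translations.
\item[(R3)] $c_{j+1}^{1/\delta}=c_j$ in each chain.
\item[(R4)] $\tau_1^{-1}\circ q\circ\tau_1=D'\circ q$ and $D_1^{-1}\circ q\circ D_1=q^2$.
\item[(R5)] In the first case, $g$ equals its reference word. In the second, $g$ commutes with $1,\tau_1,\tau_2$ and $D$.
\end{enumerate}
In the coordinate $u$, all frames of these words are affine up to $O(\delta)$. So they are polynomial, by expansion in $\delta$. Put $\kappa=\max\|P_s\|/\ell$. Then each relation $s$ has relative error $O(|s|\kappa)$. Subtracting a coboundary from the errors does not change these relative errors.

Subtract a coboundary so that $e_1=0$. By (R1), $e_o(t+1)-e_o(t)=O(\kappa)$. So the errors frozen at time $t$ satisfy the linearized relations (R2) up to $O(\kappa)$.

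An exact polynomial solution of these linearized relations has the form $e_o=o^*h_0-h_0$. To see this, use the Poincar\'e lemma for polynomial differences to reduce to $e_{\tau_1}=e_{\tau_2}=0$. Then the errors of the linear operations are translation invariant, hence constant. A constant $h_0$ removes $e_D$, and commutation with $D$ forces the other constants to vanish.

This is linear algebra in a fixed dimension, independent of $\ep$. So after subtracting a second coboundary, whose potential changes by $O(\kappa)$ at each step, the idle and affine operations have errors $O(\kappa)$.

By (R3), the same holds along the first two chains. Indeed, the average of the operators $(c_{j+1}^i)^*$, $0\leq i<1/\delta$, combined with the time shifts, has a bounded inverse, since its limit is triangular with positive diagonal. Now (R4) gives
$$\tau_1^*e_q-e_q=O(\kappa),\qquad D_1^*e_q-2e_q=O(\kappa+\delta\|e_q\|).$$
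On fields independent of $x$, the eigenvalues of $D_1^*$ are $1/2$ and $1$. So $e_q=O(\kappa)$, and (R3) extends this to the third chain. In the first case, (R5) now gives $e_g=O(\ell\kappa)$.

Let $\Pi$ be a linear left inverse of $h\mapsto(o^*h-h)_{o=\tau_1,\tau_2,D}$. In terms of the original errors, define
$$h(t+1)=\Pi\big((e_o(t)-e_1(t))_{o=\tau_1,\tau_2,D}\big).$$
This formula recovers the potential of any coboundary. So $h$ differs by $O(\kappa)$ from the potential that we have subtracted.

In the second case, choose the potential at the image center so that $e_g=0$. By (R1) and (R5), the errors of $1,\tau_1,\tau_2,D$ at that center are then $O(\kappa)$. So this potential also differs from $h$ by $O(\kappa)$.

In both cases, (\ref{cob}) differs from the error of the word $1^{T-1}g$ by $O(\ell\kappa)=O(\max\|P_s\|)$. By the Hahn--Banach theorem, the $r$-jet of the difference is a bounded linear function of the $P_s$. Replace $1^{T-1}$ by the word that Lemma \ref{feed} gives for this function. The error now has the $r$-jet of (\ref{cob}). On the discs in the statement we have $|u|=O(\ep)$, so the Taylor remainder is negligible. $\Box$

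\medskip
We also need an operation that treats two nearby points differently. Take a second family of centers, called {\it secondary}. They lie within $\ep^3\varrho$ of the first ones and have scales $\varrho_c\leq\ep\varrho$. For the operations added below, (H) is assumed at the secondary scales only.

\begin{proposition}\label{second}
Let $g$ be a moderate operation. Suppose that, on the disc about each secondary center, it is a translation which is a product of two operations as in Proposition \ref{rigid}, each a translation near every center. Then the conclusion of Proposition \ref{rigid} holds for $g$, with the same $h$, on the discs of radius $O(\ep^2\varrho_c)$ about the secondary centers.
\end{proposition}

{\it Proof.} Let $\mathbf i$ be the word of Proposition \ref{rigid} for the identity. Let $\mathbf v_c$ be the product of the words for the two operations that agree with $g$ near $c$. Let $\mathbf v=1\cdots1g$ have the same length as $\mathbf v_c$.

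Apply Lemma \ref{feed} at the secondary centers to $\mathbf i$, $\mathbf v\mathbf v_c^{-1}$ and $\mathbf v_c\mathbf v_c^{-1}$. Their errors are polynomial at the secondary scales. The errors of the last two differ by $E_{\mathbf v}-E_{\mathbf v_c}$. So we can choose $\Lambda_c$ such that the resulting word, followed by $\mathbf v$, has at $c$ the same $r$-jet of error as $\mathbf i\cdots\mathbf i\,\mathbf v_c$. The latter error telescopes to (\ref{cob}). $\Box$

\medskip
Adding copies of $\mathbf i$, we give all these words a common length, which is a power of $2$.

\subsection{Writing isotopies with finitely many letters}

Identify $\mathbb R^2$ with $\mathbb C$. Let $\chi$ be a radial cutoff, equal to $1$ near $0$ and supported in $|z|<1/10$. For $c\in\mathbb C$, put $V_c=\chi c$ and $V_c'=\chi\,{\rm Re}(\bar zc)\,iz$. Let $J$ be a radial twist supported in $|z|<1/5$, with $J(z)=e^{i|z|^2}z$ on the support of $\chi$. The {\it ordinary letters} are
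$$\id,\qquad J^{\pm1},\qquad\exp(\pm\ep^jV_c),\quad\exp(\pm\ep^jV_c')\qquad(c=1,i;\ \ 8\leq j\leq2A).$$

\begin{lemma}\label{univ}
Let $\varrho=\ep^4$ or $\ep^7$. Let $\Phi_t$, $0\leq t\leq t_*$, be a moderate isotopy supported in $|z|\leq\varrho$, of frequency $\nu$. This means that it is a concatenation of isotopies of unit duration, whose fields have size $\varrho$ and are smooth at scale $\varrho/\nu$ in space and $1/\nu$ in time. Assume $t_*,\nu\leq\ep^{-C}$.

Then $\Phi_{t_*}$ is $\approx$ the value of a word of length at most $(t_*\nu/\ep)^C$ in ordinary letters. Its frames are moderate and have the form $\Xi\circ\Phi_t$. On $|z|\leq\varrho$, the map $\Xi$ has size $\varrho$ and is smooth at scale $\delta^{1/12}\varrho/\nu$. It pulls back fields smooth at scale $\varrho$ to fields smooth at this smaller scale, multiplying their size by at most $\ep^{-C}$.
\end{lemma}

{\it Proof.} Suppose first that $\nu=O(1)$. Put $\eta=\delta^{1/100}$. Take a radial kernel $K$ of integral one, supported in $|z|\leq\eta\varrho$, with sufficiently many vanishing moments. Convolution, followed by a Riemann sum of mesh $\eta^2\varrho$, writes the field with accuracy $\ep^A$ as a sum of translates of fields $K(z)c$.

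Expand $K$ in a Fourier series in the variable $|z|^2$. Only the modes $|n|\leq\varrho^{-2}\eta^{-3}$ matter at this accuracy. A direct computation gives
$$\chi\,c\,e^{-in|z|^2}=(J^n)^*(V_c+2nV_c').$$
So the field is $\approx$ a sum of $\ep^{-C}$ conjugates of the fields $V_c,V_c'$, by powers of $J$ and by flows of $V_1,V_i$ for times $O(\varrho)$. Apply splitting, and expand each flow time in base $1/\ep$. On $|z|=O(\varrho)$ the conjugating maps turn points by $O(\eta^{-3})$. This gives the assertions about $\Xi$.

For general $\nu$, write the field as a sum of $O(\nu^2)$ fields supported in discs of radius $\varrho/\nu$. Each is the pull-back of $\nu$ times a field of bounded frequency, by the time $\log\nu$ map of a cut-off dilation field about the center of its disc. We take the derivative of this dilation field to have norm at most $1$. By the variational equations, its flow and the inverse of its derivative are smooth at scale $\varrho/\nu$, up to logarithms. Splitting now reduces the statement to the first case. $\Box$

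\section{Proofs}

{\it Sketch of the proofs.} Until the last subsection the drift is along $x$, which will become the vertical direction of the torus.

The model $F$ is a translation by $1$ along a circle of length $M$, modified by a word whose letters are placed along the circle. The return map of $F$ is the value of this word. We choose the word so that its value contains a small copy of $F$. The rotation number $\omega$ then satisfies $\omega=1/(M-\omega)$.

A perturbation of $F$ produces errors in the copy. These errors are larger, but they have a special form, and errors of this form are cancelled at the next two renormalizations. So the perturbation stays small at all levels.

\subsection{The model}

Let $w=\ep^7$, let $W$ be the disc $|z|\leq w$, and let $p_i=(iw/10,0)$ for $i=-1,0,1$. We add two letters $\Theta^{\pm1}$.

Fix a diffeomorphism $\Theta_*(x,y)=(x+a(x)b(y),y)$. Here $a\geq0$ is supported in $(1/20,19/20)$ and equals $4/5$ near $1/10$. The function $0\leq b\leq1$ is supported in $|y|\leq1/10$ and equals $1$ on $|y|\leq1/20$. Fix also a diffeomorphism supported near $[0,1]\times\{0\}$, which has product form on $[0,1]\times[-1/5,1/5]$ and contracts by $1/2$ the discs of radius $1/5$ about $(0,0)$ and $(1,0)$. Let $Z$ be its $\log_2(1/w)$-th iterate, and put $\Theta=Z\Theta_*Z^{-1}$.

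Thus $\Theta$ preserves horizontal lines and moves points to the right, and it moves them most on the axis. It is the identity near $p_0$. Near $p_1$ it is the translation taking $p_1$ to $p_{-1}+(1,0)$.

The strips $|x-m|\leq1/2$, $m\in\mathbb Z$, are called {\it cells}, and they are grouped into {\it windows} of eight cells. Let $\mathbf g$ be a word of $N$ letters, and put $M=8N$. Let $G$ be the $M$-periodic diffeomorphism that applies the $n$-th letter in the $n$-th window, with its origin at the center of the fourth cell. The model is
$$F=G+(1,0).$$
The {\it phase} of an orbit $(x_n,y_n)$ is $(x_n-n,y_n)$. While the orbit crosses a window, its phase undergoes the letter of that window, extended $1$-periodically. So one lap applies the value of $\mathbf g$ to the phase.

The {\it cores} are the discs of radius $\ep^3$ about the centers of the cells, with one exception. In the two cells of a letter $\Theta^{\pm1}$, we take instead the discs of radius $\ep^{10}$ about the points visited by the orbits that enter with phases $p_0$ and $p_{\pm1}$. On these discs $F$ is a translation.

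\medskip\noindent{\bf Protected letters.} Apply Propositions \ref{rigid} and \ref{second} to the letters, on the phase cylinder. There is one center, $0$, of scale $\ep^4$. For $\Theta^{\pm1}$, the secondary centers are $p_0$ and $p_{\pm1}$, of scale $\ep^{12}$. Write each local operation as a word by Lemma \ref{univ}. Complete all operations with idle letters, at least $25$ at each end, to a common length that is a power of $2$.

For each letter we obtain a word with value $\approx$ that letter, which we call the {\it protected letter}. These words have a common length $T_*\leq\ep^{-C}$. The word $\mathbf g$ will be a concatenation of protected letters.

We follow only points which, between protected letters, have phase $O(w)$, and which are within $\ep^{14}$ of $p_0$ or $p_{\pm1}$ when the next one is $\Theta^{\pm1}$. Their orbits stay in the cores, and even in the concentric discs of relative radius $O(\ep)$.

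\subsection{A word that reproduces itself}

The word will consist of $B$ {\it epochs}. Each epoch has $4Q$ {\it blocks}, and each block has $L$ letters. These numbers are powers of $2$, with $B\leq\ep^{-2}$ and $Q=O(L)$. The number $L=\ep^{-C}$ is chosen last.

The {\it track} is the rectangle $[-1/2,M-1/2]\times[-H,H]$, where $H=O(1)$ is large. We place it in $W$ by a diagonal affine map, with length $w/2$ and a very small vertical unit $\ep^C$. Cells, windows, blocks and epochs also denote the corresponding parts of the track.

A {\it macro} is a moderate isotopy of $W$ with duration and frequency $O(\ep^{-C_0})$, where the absolute exponent $C_0$ does not depend on that of $L$. For $L$ large, Lemma \ref{univ} writes any macro in one block, using protected letters. Its {\it text} is the resulting word of $L$ letters. We also count as macros the blocks that perform a protected $\Theta^{\pm1}$.

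\begin{description}
\item[Step 1.] {\it Moving the track.}
\end{description}

A {\it band} is a horizontal rectangle in $W$, divided into cells. We use three kinds of moves.
\begin{itemize}
\item Affine maps between bands, of distortion $\ep^{-C}$. They have bounded frequency and logarithmic duration.
\item Horizontal and vertical shears.
\item {\it Cuts} along vertical lines. We run, for a logarithmic time, a horizontal field with hyperbolic zeros which repels from these lines. For $b$ equal pieces, this is a sine field of frequency $b$. Leave out a {\it cut strip}, one hundredth of a cell wide, about each line. The remaining pieces are compressed into well separated boxes. They can be moved by shears and then restored by the reverse flow.
\end{itemize}
Throughout a cut, the map has bounded distortion, to all orders, on intervals of length $d/2$ at distance $d$ from the lines. This follows by linearizing the field at its zeros.

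With these moves we can {\it stack} the $b$ pieces one above another and make the stack into a thin band. Repeating this at most $C$ times with $b\leq1/\ep$, we stack a band into pieces of any dyadic number of windows. The resulting map and its inverse are $\ep^{-C}$-Lipschitz. We define three maps in this way.

The {\it fold} stacks the $B$ epochs and then changes their heights, by shortening them, shearing them apart, shearing vertically and aligning them again. In the folded band, epoch $j$ is a very thin strip at height
\begin{equation}\label{height}
n(j)+\ep^3\cos\big(2\pi(j+1/4)/B\big).
\end{equation}
Here $n(j)=O(1)$ is an integer that codes the instruction of the epoch, defined in Step 3. These heights are distinct. The fold is affine on each epoch, with the same linear part.

The {\it bend} $\beta$ places the track, less thin strips at its two ends, along a round annulus in $W$. The angle is $-2\pi x/M$ and the radius is affine in $y$. To obtain it, compress the track by a cut, pass to polar coordinates on the resulting box, and restore it in the angular variable.

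The {\it shift} $S$ advances the track cyclically by one cell. Consider the intervals
$$I_{-1}=[-\tfrac32,-\tfrac12],\qquad I_0=[-\tfrac12,M-\tfrac32],\qquad I_1=[M-\tfrac32,M-\tfrac12],$$
each shortened by $1/40$ at both ends. Horizontal moves give a map $\theta_0$ that sends $I_i$ affinely into the $\ep^{15}$-neighborhood of $p_i$. We arrange that the images of $I_1$ and $I_{-1}$ differ by $p_1-p_{-1}$, and that $\theta_0$ is independent of the height on the support of $\Theta$. Let $S$ be $\theta_0^{-1}\Theta\theta_0$, followed by a cut-off translation by one cell to the right.

Let $\pi:\mathbb R\to\mathbb R$ be the non-decreasing function of the horizontal phase which equals the coordinate $x$ on the track, is constant between consecutive copies of the track, and satisfies $\pi(\phi+1)=\pi(\phi)+M$. Let $\theta$ be the restriction of $S$ to the axis. Then
\begin{equation}\label{shift}
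S(\phi,y)=(\theta_y(\phi),y),\qquad\theta_y\leq\theta,\qquad\pi\circ\theta=\pi+1\ \text{ on }I_0\cup I_1,
\end{equation}
and $\theta_y=\theta$ at the heights of the track.

\begin{description}
\item[Step 2.] {\it Let $\gamma$ be the end of a bounded isotopy supported in the interior of a window of a band, and let $\lambda$ be a power of $2$. The map that applies $\gamma$ in every $\lambda$-th window, and is the identity elsewhere in the plane, is $\approx$ the end of a macro.}
\end{description}

{\it Proof.} Extend the band to a height $\ep^{-C}$, and stack it into pieces of $\lambda$ windows. If the band is the track, use the fold as the first stacking. Let $\varphi(x)$ be supported in the interior of the window. Conjugating a vertical shear of the stack, after magnifying this window, gives a map $K_\varphi$. On the band minus the cut strips it equals $(x,y+\varphi(x))$, with $\varphi$ extended periodically. Everywhere, it moves points very little compared with the height of the band, because the stacking is $\ep^{-C}$-bi-Lipschitz.

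Let $g$ be a diffeomorphism of $y$ with bounded support, cut off in the margins at the two ends of the band. The commutator of $K_\varphi$ and $g$ is supported in the band. It preserves the cut strips, and it is given by the obvious formula outside them.

To get rid of the strips, use two systems of cuts whose strips are disjoint and lie in the margins of the windows. With the first system, commute $K_{\eta\varphi}$ with a cut-off dilation of $y$. This gives a family $\Phi_\eta$ equal to $(x,y+\eta\varphi(x))$ at the heights of interest. With the second, commute $g$ with $K_{\varphi'}$, where $\varphi'$ is a large constant on the support of $\varphi$. This gives a map equal to $g$ on the part of the support of $\Phi_\eta$ that lies outside the strips. Each of these two maps is the identity on the strips of the other. So their commutator is exactly periodic and is supported in the chosen windows. Its velocity at $\eta=0$ is
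$$\varphi(x)\,(1/g'(y)-1)\,\partial_y.$$

Fix $g_0\neq\id$ and put $\psi_0=1/g_0'-1$, so that $\int\psi_0>0$. For any small compactly supported $\psi$ there is a constant $c$ such that $1/g'=1+\psi+c\psi_0$ defines a compactly supported $g$. So every field $\varphi(x)\psi(y)\partial_y$ is a combination of two of our velocities. Conjugation by a slight linear shear gives a second direction.

Expand the field that generates $\gamma$ in Fourier series, with cutoffs, and truncate at frequency $\delta^{-1/12}$. Splitting, in the coordinates of the window, finishes the proof. $\Box$

\begin{description}
\item[Step 3.] {\it The program.}
\end{description}

We apply Subsection \ref{correct} a second time, now on the track. The centers are those of the cells, with scale $1$. The secondary centers are those of the cores, with scale $\ep$ for the cores of radius $\ep^3$ and $\ep^8$ for the others.

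Write $G=G_2G_1$, where $G_1$ contains the ordinary letters and $G_2$ the letters $\Theta^{\pm1}$. The {\it program} is the concatenation of the words that Propositions \ref{rigid} and \ref{second} give for $G_1$, $G_2$ and $S$. We follow these by copies of the word for the identity, until the length is a power of $2$ of order $\ell/\ep$. The value of the program is $\approx S\circ G$.

The program does not depend on $\mathbf g$, in the following sense: each of its operations other than $S^{\pm1}$ acts in each window by a diffeomorphism determined by the letter of that window. These diffeomorphisms are bounded maps, possibly conjugated by dilations. We take the dilations to be linear near the points that we follow. So they are products of $O(\log(1/\ep))$ maps from a list of $O(1)$ bounded maps.

Number the letters, and suppose that $\Psi$ is a map that raises each window, less thin margins, by $10$ times the number of its letter. Let $\gamma,\gamma'$ be supported in a window, in $|y|\leq1$. Let $\gamma_a$ be $\gamma$ moved up by $10a$, and extend $\gamma_a$ and $\gamma'$ to all windows. Then
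$$[\Psi^{-1}\gamma_a\Psi,\ \gamma']$$
acts as $[\gamma,\gamma']$ in the windows with letter $a$, and it is the identity everywhere else. By smooth perfectness, each operation is therefore a sequence of $O(\log(1/\ep))$ {\it instructions} from a list of $O(1)$: the identity, periodic maps as in Step 2, $S^{\pm1}$ and $\Psi^{\pm1}$. We give these sequences a common dyadic length.

Each instruction $Y$ is performed by one epoch, with value $\approx\beta Y\beta^{-1}$. The epoch begins with an idle block and $\beta^{-1}$, and it ends with $\beta$ and an idle block. This fixes $B$. For $Y\neq\Psi^{\pm1}$ it uses $O(1)$ further macros, at fixed positions, and the other blocks are idle. It remains to write $\Psi$, which depends on the word that we are constructing.

\begin{description}
\item[Step 4.] {\it The word can be chosen so that its own epochs perform $\Psi^{\pm1}$.}
\end{description}

{\it Proof.} The epoch for $\Psi$ works in the folded band. It contains three {\it passes} of $Q$ blocks each, at fixed positions. The second pass will be a sequence $a_1,\dots,a_Q$ of five macros, numbered $0$ to $4$:
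\begin{itemize}
\item do nothing;
\item move the band one window to the left;
\item move it one block to the right;
\item move it one unit down;
\item {\it kick}: near height $0$, raise the first window of every block position by $10$ vertical units of the track. This is a macro by Step 2.
\end{itemize}

For $a=0,\dots,4$, let $c_a^{\pm}$ be the following macro. It raises by $\pm a$ the three blocks currently lying at the initial positions of the three passes, and then it moves the band one block to the left. The sharp edges of this shear are made with cuts.

Divide the block positions in an epoch into $O(1)$ segments: the three passes, each position used for another non-idle macro, and the idle stretches. Let {\it tag} be the macro that raises the segments by different integers. Between $\beta^{-1}$ and $\beta$, the epoch for $\Psi$ is
$$\text{fold, tag},\quad c^+_{a_1}\cdots c^+_{a_Q},\ \text{return},\quad a_1\cdots a_Q,\quad c^-_{a_1}\cdots c^-_{a_Q},\ \text{return},\quad\text{tag}^{-1},\ \text{fold}^{-1}.$$
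Here {\it return} moves the band $Q$ blocks to the right.

There are $O(1)$ macros altogether, and none of them depends on the sequence $(a_i)$. So their texts are fixed. After the first pass and return, the integer height of a block records the instruction of its epoch and its segment. If it is the $i$-th block of a pass, the height also records $a_i$. We choose the integers in the fold and in the tag so that these data can be read from the sum. Hence the height of a block determines its macro, by a rule independent of $(a_i)$.

Now define $(a_i)$. Go through the $O(1)$ heights. For each height, go through the text of the corresponding macro. At each letter, kick as many times as the number of the letter, and move one window to the left. At the end of the text, move one block to the right and one unit down. When all heights have been treated, a further fixed block after the pass moves the band back up. This takes $O(L)$ macros, a bound known in advance, so it fits in $Q$ blocks.

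Every window is thus raised by $10$ times the number of its letter, as required. We cut off the motions of the band outside a region that contains the supports of all the shears. Then the translated kicks have equal or disjoint supports, and each occurs $O(1)$ times. The translated shears of the first pass have disjoint supports. So the frames are moderate, and the third pass undoes the first on the whole plane. Replacing the kick by its inverse gives $\Psi^{-1}$. $\Box$

\medskip
This defines $\mathbf g$, and so $F$. The frames of $\mathbf g$ are moderate, and
\begin{equation}\label{value}
\text{value of }\mathbf g\ \approx\ \beta\circ S\circ G\circ\beta^{-1}\quad\text{on the whole phase plane.}
\end{equation}
Here $G$ acts on the track. After the completed words with value $\approx\id$ are cancelled, each frame contains at most two factors $S^{\pm1}$, one further $\Theta^{\pm1}$, and maps that preserve every cell of the phase plane. So no subword moves a phase horizontally by more than $8$.

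Call a point of the track {\it exceptional} if $x$ is within $1/20$ of a half-integer at distance at most $4$ from $M\mathbb Z$. Every other point with $|y|\leq3$ lies in the appropriate intervals $I_i$ whenever $S^{\pm1}$ is performed. So its $F$-orbit stays in the cores during the whole lap.

\subsection{The errors of the copy}

An {\it error} $e$ is a $C^r$ vector field on each core. Its norm is the largest $C^r$ norm, in coordinates that make each core a unit disc. Put $F^e=F\circ(\id+e)$.

Let $\mathcal Le$ be the error of the word $\mathbf g$ caused by the Taylor polynomials of degree $r-1$ of $e$ at the centers of the cores. We read it through $\beta$ and restrict it to the cores of the track, with their radii doubled. We single out three classes of errors, each with the size implicit in its definition.

\begin{itemize}
\item $e$ is {\it slow} if in window $n$ it equals $E_{a_-,a,a_+}(n)$, where $a_-,a,a_+$ are the letters of that window and of its neighbors. Each $E_{a_-,a,a_+}$ is an $N$-periodic function of a real variable, smooth at scale $T_*/\ep$.
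\item $e$ is {\it shared} if in window $t$ of epoch $j$ it equals $E_{Y,t}(j)$, where $Y$ is the instruction of the epoch. Each $E_{Y,t}$ is $B$-periodic and smooth at scale $B$.
\item $e$ is a {\it junction} error if it vanishes outside the first and last blocks of the epochs.
\end{itemize}

\begin{description}
\item[Fact 1.] {\it Insert the error of one protected letter at some moment of an operation of the program. Pulled back to the beginning of that operation, it satisfies the spatial condition in (H). Pulled back to the beginning of $\mathbf g$, it is:

(i) slow, if the track is in the bent position at that moment;

(ii) shared plus junction, if the track is folded, and possibly stacked further;

(iii) slow plus junction, in all other cases.

Sizes are multiplied by at most $\ep^{-C}$.}
\end{description}

{\it Proof.} The error of a protected ordinary letter is smooth at scale $w$ on the region that we follow. That of a protected $\Theta^{\pm1}$ is smooth at scale $\ep^{14}$ on the two discs which contain the affine images of the $I_i$.

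During a move of frequency $\nu$ in Step 1, cells have diameter $O(w/\nu)$. The move has bounded distortion on their parts that we follow, since these keep away from the cuts. The Fourier terms of Step 2 cost a factor $\delta^{1/12}$ in the scale of smoothness, and Lemma \ref{univ} costs another. So in the coordinates of a cell, at the beginning of the instruction, the error is smooth at scale $\delta^{1/6}$.

The preceding instructions of the operation have bounded distortion on the disc of radius $\delta^{1/3}\varrho_c$ about each point that we follow, and they map it to a set of bounded size. This gives the scale $\delta^{1/2}\varrho_c$ in (H). The earlier operations have frames that are bounded in the magnified coordinates. They shift cells by at most two, and on a given core they depend only on the letters of its window and of the neighboring ones. On the sets that we follow, all these maps have distortion at most $\ep^{-C}$.

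In case (i), the position of a window is a smooth periodic function of its index $n$, at scale $N$. So the error is slow.

In case (ii), fix an instruction $Y$ and a position $t$ in the epoch. The letters near that position are determined, and the frame depends on $j$ only through the height (\ref{height}). All subsequent maps, including those of Lemma \ref{univ}, are smooth in this height at scale $\ep^3$. So the error is a smooth function of $\cos(2\pi(j+1/4)/B)$, with bounded derivatives relative to its size. The only exceptions are cells that $S^{\pm1}$ has carried into another epoch, and they contribute a junction error.

In case (iii), all cuts in progress are within two cells of the ends of epochs. At distance at least half a block from these ends, the frame depends on $n$ smoothly at scale $L\ep^{C_1}$, where $C_1$ does not depend on the exponent of $L$. We take $L$ so large that this exceeds $T_*/\ep$. Multiplying by a cutoff at the scale of a block splits the error into a slow part and a junction part. $\Box$

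\begin{description}
\item[Fact 2.] {\it There is $\Gamma=\ep^{-C}$ such that:

(i) for every $e$, $\mathcal Le$ is the sum of a slow, a shared and a junction error, of sizes at most $\Gamma\|e\|$;

(ii) if $e$ is a junction error, $\mathcal Le$ is slow, of size at most $\Gamma\|e\|$;

(iii) if $e$ is slow or shared, then $\mathcal Le=F^*h-h$ up to a negligible term. Here $h$ is smooth near the centers of the cells, of size at most $\Gamma$ times that of $e$.}
\end{description}

{\it Proof.} Assertion (i) follows by summing Fact 1 over the word. The first and last blocks of each epoch are performed with the track bent, which gives (ii).

Let $e$ be slow. By Lemma \ref{univ}, the operations from which the protected letters are made have errors that satisfy (H), and these errors are periodic along $\mathbf g$. So each protected letter has an error of the form (\ref{cob}). The sum over $\mathbf g$ telescopes, and the potentials at its two ends are equal.

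Let $e$ be shared. Epochs with the same instruction have the same text. So the error of an operation of the program is a periodic function of the time at which it is performed, smooth at the scale of the whole program. With Fact 1, this gives (H). Now the sum of the errors (\ref{cob}) over the program telescopes, again with equal potentials at the two ends. It holds on the doubled cores, by our choice of scales in Step 3. $\Box$

\subsection{Renormalization}

Near the ends of the track, and away from it, the copy is not accurate. We allow for this in the next definition. Put $\xi=\ep^{A/2}$.

\begin{description}
\item[Definition.] A {\it system} is a set of steps $(x,y)\to(x',y')$ in the plane, invariant under translation by $(M,0)$, together with an error
\begin{equation}\label{bounds}
e=e_0+e_{\rm junction}+e_{\rm shared}+e_{\rm slow}
\end{equation}
whose terms have sizes at most $\xi$, $\Gamma\xi$, $\Gamma\xi$ and $\Gamma^3\xi$. It contains the steps $z\to F^e(z)$ for all $z$ in the cores. Each of its steps satisfies one of the following conditions.

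(a) The image is within $\xi^{1/2}$ of $F(x,y)$, and it equals $F^e(x,y)$ if $(x,y)$ is in a core.

(b) $|y|,|y'|\geq2$ and $x'\leq x+1+\xi^{1/4}$.

(c) For some half-integer $m$ at distance at most $6$ from $M\mathbb Z$, we have $x+1\geq m-1/10$ and $x'\leq m+1/10$.
\end{description}

A {\it trajectory} is a finite sequence of steps. It is {\it steady} if $x_j-x_i>j-i-40$ for all $i<j$. A {\it lap} is a steady trajectory from the first passage beyond $x=iM+99.5$ to the first passage beyond $(i+1)M+99.5$.

Recall that $F$ is the unit translation within distance $199$ of $M\mathbb Z$, and also where $|y|\geq1$. To a phase $(\phi,y)$ we associate the point with coordinates $\pi$ and the vertical coordinate of the track, both evaluated at $\beta^{-1}(\phi,y)$. In this way every lap defines a {\it renormalized step}.

\begin{proposition}\label{renorm}
After a change of coordinates that moves points by less than $\xi^{1/2}$, the renormalized steps of a system form a system. Its steps $z\to F^{e'}(z)$ come from laps that stay in the cores.
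\end{proposition}

{\it Proof.} We say that a quantity is tiny if it is $O(\ep^{-C_r}\xi^{1/4})$. By steadiness, the steps of type (c) in a lap occur only in the idle stretch at its end, and the lap does not leave this stretch afterwards. Before the first such step there are two possibilities. If all steps have type (a), then the phase follows the frames of $\mathbf g$ within $\ep^{-C_r}\xi^{1/2}$. If one has type (b), then $|y|>3/2$ throughout, and the horizontal phase increases by a tiny amount at most. Let $(x,y)\to(x',y')$ be the renormalized step.

{\it Case 1: the lap has a step of type (c).} Let $\phi_*$ be the horizontal phase before the first one. There is a half-integer $\phi_0\leq\phi_*+1/10$ such that the phase after this step is at most $\phi_0+1/10$. Later steps of type (c) cannot use a larger half-integer, and the other steps add a tiny amount. So the final phase is at most $\phi_0+1/5$. Hence $x'\leq m:=\pi(\phi_0)$, and $m\in M\mathbb Z-1/2$. On the other hand, $\phi_*\geq\phi_0-1/10$. By (\ref{shift}) and (\ref{value}), this forces $x+1\geq m-1/20$. The renormalized step has type (c).

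{\it Case 2: the lap has a step of type (b) and none of type (c).} Both ends are far from the track in height, and $x'-x$ is at most tiny. The renormalized step has type (b).

{\it Case 3: all steps have type (a).} The lap agrees with (\ref{value}) up to $\ep^{-C_r}\xi^{1/2}$. If $x$ is exceptional, near the half-integer $m-1$, then (\ref{shift}) and monotonicity give (c). If $x$ is not exceptional and $|y|>3$, then (\ref{shift}) gives (b). In the remaining case the lap stays in the cores. There its steps are those of $F^e$, so the renormalized step is within $\ep^{-C_r}\xi$ of $F$. This gives the distance bound in (a).

It remains to find the new error. On the part of a core that is visited, of relative radius $O(\ep)$, the Taylor remainder of $e$ has rescaled $C^r$ norm $O(\ep^{r-1}\|e\|)$. The frames map the doubled cores of the track into these parts with bounded rescaled derivatives. Pull each step of the lap back by its frame. It becomes the identity, plus a smooth field linear in the Taylor polynomial, plus a remainder that is negligible or quadratic. Composing, the renormalized map on the doubled cores is $F\circ(\id+e'')$, where
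$$e''=\mathcal Le+(F^*h_1-h_1)+O\big(\ep^{r-C}\Gamma^3\xi+\ep^{-C_r}\xi^2+\ep^{A-C_r}\big)$$
in the $C^r$ norm. The term with $h_1$ appears because a lap begins $100$ idle cells after the beginning of $\mathbf g$.

We choose $r$ larger than the absolute exponents in the first remainder, and then $A$ much larger than $C_r$. The remainder is then $o(\xi)$. Apply Fact 2 to the four terms of (\ref{bounds}). Up to $o(\xi)$ and a coboundary $F^*h-h$, the error $e''$ is the sum of a junction error and a shared error of size at most $\Gamma\xi$, and a slow error of size at most $\Gamma\xi+\Gamma^2\xi$.

Conjugate by $\id+h$, with $h$ cut off near the centers of the cells. This removes the coboundary, up to another $o(\xi)$, and moves points by at most $\ep^{-C_r}\xi$. It preserves (a), (b) and (c), which hold with room to spare. We put all the $o(\xi)$ terms in $e_0$. $\Box$

\medskip
Let
$$\omega=\frac{M-\sqrt{M^2-4}}2,\qquad v=M\omega.$$
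Then $\omega$ is irrational, $1<v<2$, and $M(v-1)=v^2/M$.

\begin{lemma}\label{speed}
Every trajectory of a system satisfies $x_n-x_0\leq vn+40$. There are arbitrarily long orbit segments of $F^e$ in the cores with $x_n-x_0\geq vn-40$.
\end{lemma}

{\it Proof.} Call $x_n-x_0-vn$ the {\it excess} of a trajectory. Consider $q$ consecutive laps, whose renormalized trajectory has excess $d'$. The displacement is $Mq$, up to $2$. The phase increases by $(vq+d')/M$, up to $2$. The duration is the displacement minus the increase of the phase. Since $M(v-1)=v^2/M$, the excess $d$ of the laps satisfies
\begin{equation}\label{excess}
|d-vd'/M|\leq6.
\end{equation}

We prove the upper bound for all systems at once, by induction on $n$. If the trajectory is not steady, remove a piece with excess at most $-40$. The two remaining pieces are shorter, so the total excess is at most $40-40+40$.

If it is steady, divide it into complete laps and two incomplete ones. An incomplete lap has excess at most $10$, since subwords of $\mathbf g$ move phases by at most $8$, and steps of types (b) and (c) add less than $1$. The renormalized trajectory of the complete laps is shorter. By Proposition \ref{renorm}, induction and (\ref{excess}), their excess is at most $7$. The total is less than $40$.

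For the lower bound, renormalize $j$ times and take one step of the resulting system, from a core. By Proposition \ref{renorm}, it comes from an orbit segment in the cores at each previous level. The length of the original segment tends to infinity with $j$, and by (\ref{excess}) its excess is at least $-40$. $\Box$

\subsection{Proof of Theorems 1 and 2}

Consider the torus with vertical coordinate $x\in\mathbb R/M\mathbb Z$ and horizontal coordinate $y\in\mathbb R/20\mathbb Z$. Let $\iota(x,y)=(-x,y+10)$. The map $G$ is supported in $|y|\leq1$. Choose a smooth function $\lambda(y)$ with $|\lambda|\leq1$, equal to $1$ on $|y|\leq4$, with $\lambda(y+10)=-\lambda(y)$ and $\lambda(5)=0$.

Choose also a smooth function $\chi_k:\mathbb R\to\mathbb R$ with $\chi_k(x+M)=\chi_k(x)+k$, which takes integer values outside the $1/100$-neighborhood of $1/2+M\mathbb Z$. For $k=0$, we ask that $\chi_0(0)=0$ and $\chi_0(1/2)=1$. Let $f_0$ be the composition, in this order, of
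$$G,\qquad\iota G\iota,\qquad(x,y)\mapsto(x+\lambda(y),y),\qquad(x,y)\mapsto(x,y+20\chi_k(x)).$$
After rescaling the two circles, $f_0\in{\rm Diff}_k^\infty({\rm T^2})$.

Let $f$ be sufficiently $C^r$-close to $f_0$, and represent $y$ in $[-10,10)$. The steps of the lift of $f$ form a system, with $e=e_0$. Indeed, those that end within $1/50$ of $1/2+M\mathbb Z$ have type (c). The others have type (a) if $|y|\leq3$. If $|y|>3$ they have type (b), because $\iota G\iota$ changes $x$ by less than $1$ and is supported where $\lambda=-1$.

By Lemma \ref{speed}, the largest vertical rotation number of $f$ is $v/M=\omega$. The same argument applies to $\iota f\iota$, so the smallest is $-\omega$. This proves Theorem \ref{t1}, with $r_0=r$. Since $f_0$ is $C^\infty$, it also gives a non-empty open set in every higher class.

For $k=0$, the points with $y=5$ and $x=0$ or $x=1/2$ are fixed by $f_0$. Their rotation vectors are distinct and horizontal. Together with a vector of height $\omega$, they span a triangle, so the rotation set of $f_0$ has interior. The rotation set is continuous in the Hausdorff metric at maps for which it has interior \cite{mz2}. Being convex, it has interior for all nearby maps. This proves Theorem \ref{t2}. $\Box$

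\end{document}
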